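# Tight bounds for non-uniform buy-at-bulk network design, offline and online

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study undirected non-uniform multicommodity buy-at-bulk with $k$ requests. Offline, we give a deterministic $O(\log k)$-approximation for arbitrary demands and for edge and node costs. With node costs this is optimal unless P = NP. Online, with edge costs and unit demands, we show that the optimal competitive ratio is $\Theta(\log^2 k/\log\log k)$. For node costs we give the first polynomial-time polylogarithmic-competitive algorithm, answering a question of Chakrabarty, Ene, Krishnaswamy and Panigrahi. For polynomially bounded total demand its ratio is $O(\log n\log k)$, matching the lower bound from online set cover.

## 1. Introduction

We are given an undirected graph of size $n$. Each edge and vertex has a *cost* $c\ge0$ and a *length* $\ell\ge 0$. In an *edge-cost* instance, vertices have zero cost and length. There are $k$ requests $(s_i,t_i)$ with demands $d_i>0$. We must choose $s_i$–$t_i$ paths $P_i$ minimizing
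$$c\Big(\bigcup_i P_i\Big)+\sum_i d_i\,\ell(P_i).$$
This is the standard two-metric form of non-uniform buy-at-bulk. It captures monotone subadditive cost functions up to a constant factor [CHKS10].

In the online problem the graph is known, and each request must be routed irrevocably on arrival. There we assume $d_i\ge1$ and write $W=\sum_i d_i$. Neither $k$ nor $W$ is known in advance, and randomized algorithms face an oblivious adversary. Logarithms are base 2, and $k\ge4$ in asymptotic bounds.

### Previous results

**Offline.** The ratio $O(\log k)$ is known for a single sink [MMP08, CHKS10]. For the general problem, Chekuri, Hajiaghayi, Kortsarz and Salavatipour [CHKS10] obtained $O(\log^4k)$. Kortsarz and Nutov [KN11] obtained $O(\log^3 n)$ for polynomial demands. Chekuri and Jain [CJ24] gave the first polylogarithmic bound on the integrality gap.

The best bound I know is $O(\log^2k/(\log\log k)^2)$, by Gholami and Hajiaghayi [GH26]. They also prove an integrality gap of $\Omega(\log k/\log\log k)$ for edge costs. (Their arXiv entry is also listed with "Tight Approximation" in its title. The text I have seen states the bounds just quoted. If another version proves a tight offline bound, Theorem 1 may overlap with it.)

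With node costs the problem contains set cover [KR95]. So the integrality gap is $\Omega(\log k)$, and an $o(\log k)$-approximation is NP-hard [DS14].

**Online.** Meyerson [Me04] gave an $O(\log^4 n)$-competitive algorithm for a single sink and edge costs. Chakrabarty, Ene, Krishnaswamy and Panigrahi [CEKP15] gave the first multicommodity algorithm. Their ratio works out to $O(\log^2k\log^9n)$, and Nagarajan and Shen [NS17] saved a factor $\log^2 n$. General demands cost a further logarithmic factor in the demand range in [CEKP15]. The lower bound recorded there is $\Omega(\log k)$, from online Steiner tree [IW91].

For node costs, [CEKP15] need quasi-polynomial time to get a polylogarithmic ratio. They ask for a polynomial-time algorithm, even for a single sink.

### New results

The natural LP has a variable $x\ge0$ for each edge and vertex. For each $i$ it sends a unit $s_i$–$t_i$ flow within the capacities $x$. It minimizes $c\cdot x+\sum_i d_i\ell_i$, where $\ell_i$ is the average length of flow $i$.

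**Theorem 1 (offline).** Given a feasible LP solution and positive numbers $h_i\ge\ell_i$, a deterministic polynomial-time algorithm finds a subgraph of cost $O(\log k)\,c\cdot x$ that contains, for every $i$, an $s_i$–$t_i$ path of length $O(\log k)\,h_i$. Consequently, buy-at-bulk with edge and node costs and arbitrary demands has an $O(\log k)$-approximation relative to the LP.

This settles the approximability and the integrality gap for node costs up to constants. For edge costs it settles the gap up to a factor $O(\log\log k)$. It also gives an $(O(\log k),O(\log k))$ bicriteria approximation for length-constrained Steiner forest, with a separate length bound for each pair.

**Theorem 2 (online, edge costs).** There is a deterministic polynomial-time algorithm with competitive ratio $O(\log k\cdot\log W/\log\log W)$. For unit demands this is $O(\log^2k/\log\log k)$.

**Theorem 3 (matching lower bound).** Let $k$ be large and $k\le W\le2^{\sqrt k}$. Every randomized online algorithm has ratio $\Omega(\log k\cdot\log W/\log\log W)$ on single-sink edge-cost instances with at most $k$ requests and total demand at most $W$. For unit demands the ratio is $\Omega(\log^2k/\log\log k)$.

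So the non-uniform problem is strictly harder online than the uniform one, where a single sink admits ratio $O(\log k)$ [GRTU17].

**Theorem 4 (online, node and edge costs).** There is a randomized polynomial-time algorithm with competitive ratio $O(\log k\cdot\log(nW))$.

For $W\le\mathrm{poly}(n)$ this is $O(\log k\log n)$. When $k$ and $n$ are polynomially related, no polynomial-time algorithm does better even for online set cover, unless NP ⊆ BPP [Ko04]. This ratio was previously known for the zero-length case, node-weighted Steiner forest [BEV25].

### Method and credits

Each terminal is assigned a nearby center at each of $O(\log k)$ cost levels. We call this sequence its *tower*. Connecting consecutive levels by separate sparse spanners would lose a logarithm in length at every level. The main new step, Lemma 7, connects the bottom of every tower to its top with one logarithmic loss in total.

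Several ingredients are borrowed.

- Mixed cost–length metrics come from [MMP08]. Centers and girth arguments come from [BC97, ADDJS93].
- The choice of centers in Section 4 parallels [GH26].
- Section 3 uses ball growing [Aw85] and contraction between length scales, as in spanner constructions such as [LS22].
- Lemma 9 is an online, weighted relative of the spanners of Ben-Levy and Parter [BP20].
- Section 6 uses rent-or-buy counters [Um15] and the set cover update of [AAABN09]. As in [BEV25], one covering instance is shared by all scales.
- The lower bound composes the constructions of [IW91] and [Fo08], in the spirit of lower bounds for online priority Steiner tree [An09].

## 2. Balls, towers and legs

**Normal form.** We assume that costs lie on vertices, lengths lie on edges, and terminals have cost zero. To arrange this, subdivide each edge by a vertex carrying its cost. Attach to each original vertex a free pendant vertex that acts as its terminal. Then replace each vertex's length by adding half of it to each incident edge. This preserves both the problem and the LP, and changes $n$ by a constant factor.

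An edge-cost instance needs only the subdivision. Every vertex of positive cost then has two neighbours, both of cost zero.

Our algorithms *buy* vertices and route along walks. Shortening a walk to a path never increases the objective.

**Balls.** For $r,h>0$ and a terminal $u$, let $B_{r,h}(u)$ be the set of vertices $v$ for which some $u$–$v$ path $Q$ satisfies
$$c(Q\setminus\{v\})/r+\ell(Q)/h\le2 .$$
Such a path has length at most $2h$ and, excluding $v$, cost at most $2r$. Balls are computed by shortest paths.

A pair $(s,t)$ is *$(r,h)$-close* if $t\in B_{r,h}(s)$. This relation is symmetric and monotone in $r$. When $r$ is fixed, a vertex is *light* if $c_v\le r$ and *heavy* otherwise.

**Lemma 5.** Suppose $(s,t)$ is not $(r,h)$-close, and $P$ is an $s$–$t$ path with $\ell(P)\le h$. Then for $u\in\{s,t\}$,
$$\sum_{v\in P\cap B_{r,h}(u)}\min(c_v,r)\ge r .$$

*Proof.* We have $c(P)>r$, since otherwise the pair would be close. The shortest prefix of $P$ from $u$ with cost above $r$ lies in the ball and gives the bound. ∎

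**Towers.** Let $Z$ be an abstract set of *nodes*. Each node $z$ has an integer level $\operatorname{lev}(z)\ge0$ and weight $2^{\operatorname{lev}(z)}$. Write $w(U)$ for the total weight of $U\subseteq Z$, and put $w=w(Z)$.

A *tower* is a sequence $(z_0,\dots,z_L)$ with $\operatorname{lev}(z_a)=a$. Its *ends* are its bottom $z_0$ and its top $z_L$. For all $a<b$, the tower offers a *link* $z_az_b$ at *price* $2^b$. Towers may share nodes.

**Legs.** To use towers in the graph, fix a unit $r_0$ and put $r_a=2^ar_0$. Every node will be located at a vertex that is free or already bought. A *leg* of scale $h$ from a terminal to a level-$a$ node is a walk between them of length at most $6h$, whose unbought vertices cost at most $7r_a$.

**Lemma 6.** Suppose $(s,t)$ is $(r_L,h)$-close with $L\ge1$. Suppose both terminals have a leg of scale $h$ to a node of each level $a<L$. Then $s$ and $t$ can be given towers with a common top such that:

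- each link can be realized by a walk of length at most $16h$, whose unbought vertices cost at most $22r_0$ times the link's price;
- each terminal reaches the bottom of its tower by a walk of length at most $8h$ and unbought cost at most $11r_0$.

*Proof.* The tower of $s$ consists of the endpoints of its legs. The tower of $t$ is defined likewise, except that its top is the top of the tower of $s$. Terminal $t$ reaches that node through $s$, with length at most $8h$ and unbought cost at most $2r_L+7r_{L-1}=11r_{L-1}$.

So each terminal reaches the level-$a$ node of its tower with length at most $8h$ and unbought cost at most $11r_a$. A link is realized by joining two such walks at the terminal. ∎

## 3. Linking towers offline

**Lemma 7.** For any family of towers, one can find in polynomial time links of total price at most $8w$ such that the ends of every tower are joined by a path of at most $6\log w+4$ links.

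*Proof.* We repeatedly remove a cluster of towers and span its nodes by a tree.

*Choosing a cluster.* Call two nodes adjacent if they lie in a common remaining tower. Choose a root in some remaining tower. Let $\operatorname{dep}(y)$ be the distance from the root under this adjacency, and let $U_j=\{y:\operatorname{dep}(y)\le j\}$.

Take the least $j$ with $w(U_{j+1})\le2w(U_j)$. Then $w(U_j)\ge 2^j$, so $j\le\log w$. The cluster consists of all remaining towers that meet $U_j$. These towers lie inside $U=U_{j+1}$.

After they are removed, no node of $U_j$ appears again. So the sets $U$ of all clusters have total weight at most $2w$. It suffices to span each $U$ by a tree of price at most $4w(U)$ and height at most $3\log w+2$.

*Building the tree.* For each non-root $y\in U$, fix a remaining tower $T_y$ containing $y$ and a node $y'$ with $\operatorname{dep}(y')=\operatorname{dep}(y)-1$. Every node of $T_y$ has depth at most $\operatorname{dep}(y)$.

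Process $U$ by decreasing depth, breaking ties by increasing level. When $y$ is processed, define its *rank*
$$e(y)=\max\Big(\operatorname{lev}(y),\ \max_{v\text{ a child of }y}e(v)-1\Big).$$
If $y$ is not the root, choose its parent as follows.

1. If $\operatorname{lev}(y')\le e(y)+1$, the parent is $y'$.
2. Otherwise, the parent is the node of $T_y$ at level $e(y)+1$.

In case 2 that node exists, because $T_y$ contains all levels up to $\operatorname{lev}(y')$. In both cases the parent has smaller depth, or equal depth and larger level. It is therefore processed after $y$. So ranks are well defined, and we obtain a tree on $U$.

*Price.* The link from $y$ to its parent is offered by $T_y$ at price at most $2^{e(y)+1}$. Also,
$$2^{e(y)}\le2^{\operatorname{lev}(y)}+\tfrac12\sum_{v\text{ a child of }y}2^{e(v)} .$$
Summing over $y$ gives $\sum_y2^{e(y)}\le2w(U)$. So the tree has price at most $4w(U)$.

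*Height.* Move from $y$ to its parent. In case 1, the depth drops by one and the rank drops by at most one. In case 2, the depth does not rise and the rank rises by at least one. So $2\operatorname{dep}-e$ drops by at least one in every step.

Depths lie in $[0,\log w+1]$ and ranks lie in $[0,\log w]$. Hence the height is at most $3\log w+2$. ∎

Different requests tolerate different lengths. The next lemma handles all lengths together at constant extra cost.

**Lemma 8.** Suppose each tower $T$ has a length $\lambda(T)>0$, and the links it offers have that length. One can find in polynomial time links of total price $O(w)$ such that the ends of every tower $T$ are at distance $O(\log 2w)\,\lambda(T)$.

*Proof.* Round lengths up to powers of 5. Process the distinct lengths in increasing order, one per round.

Maintain a partition of $Z$ into *groups*, initially singletons. The invariant is that, at the start of round $\lambda$, any two nodes of a group are within distance $\lambda$ along bought links. Let $\mu(X)$ be the largest weight of a node in group $X$. The potential $\Phi=\sum_X\mu(X)$ starts at $w$.

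*Serving the round.* Consider a tower $(z_0,\dots,z_L)$ of length $\lambda$, and let $X_a$ be the group of $z_a$. Let $L'$ be the least index with $X_{L'}=X_L$. If $L'=0$, the tower is already served. Otherwise form the auxiliary tower $((X_0,0),\dots,(X_{L'},L'))$, where the node $(X,a)$ has level $a$. Its links correspond to links of the original tower at the same prices.

For each group $X$ occurring in an auxiliary tower, let $a(X)$ be the highest level at which it occurs. Then $\mu(X)\ge2^{a(X)}$. Put $Y=\sum_X2^{a(X)}$, so $Y\le w$.

The auxiliary nodes have total weight at most $2Y$. Apply Lemma 7 to them, at price at most $16Y$. By the invariant, a path of $q$ auxiliary links yields a connection of length at most $(2q+1)\lambda$. This serves all towers of the round.

*Merging.* For each occurring group $X$, take an auxiliary tower containing $(X,a(X))$, and define a partner $f(X)$ from it.

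- If $a(X)<L'$, put $f(X)=X_{a(X)+1}$. This differs from $X$ by maximality of $a(X)$.
- If $a(X)=L'$, put $f(X)=X_{L'-1}$. This differs from $X$ by minimality of $L'$.

In both cases a link of price at most $2^{a(X)+1}$ joins $X$ to $f(X)$, and $\mu(f(X))\ge2^{a(X)-1}$.

The graph with edges $\{X,f(X)\}$ has at most one cycle per component, so it is 3-colourable. Choose a colour class carrying at least a third of $Y$. For each $X$ in that class, buy the link to $f(X)$ and merge the two groups. These links cost at most $2Y$.

The merges form stars. A merged group therefore has diameter at most $3\lambda+2\lambda=5\lambda$, which restores the invariant for the next round.

*Accounting.* Merging a star lowers $\Phi$ by the sum of its $\mu$-values minus the largest one. This is at least $\sum_{X\text{ a leaf}}2^{a(X)-1}$. The claim is immediate if the star's center has the largest value. If a leaf $X$ has it, use the center's value $\mu(f(X))\ge2^{a(X)-1}$ in place of $\mu(X)$.

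So $\Phi$ drops by at least $Y/6$, while the round costs at most $18Y$. The total price is at most $108w$. ∎

## 4. Proof of Theorem 1

Let $C=c\cdot x$. If $C=0$, all flow paths are free, and we take the shortest one for each pair. Otherwise put $r_0=C/k$ and $A=\lceil\log k\rceil$. Pair $i$ uses the scale $h=2h_i$.

Decompose flow $i$ into paths and let $P$ be a random path from it. Then $\Pr[v\in P]\le x_v$, and $\Pr[\ell(P)\le h]\ge\frac12$ by Markov's inequality. Since $r_A\ge C$, we have $\mathbb E[c(P)/r_A+\ell(P)/h]\le\frac32$. So the pair is $(r_A,h)$-close.

Let $L_i\in\{0,\dots,A\}$ be the least index for which the pair is $(r_{L_i},h)$-close. If $L_i=0$, buy a witnessing path. Such paths have length at most $2h$ and cost at most $2C$ in total.

For the other pairs, consider each ball $B=B_{r_a,h}(u)$ with $a<L_i$ and $u\in\{s_i,t_i\}$. There are at most $2kA$ such balls. Taking expectations in Lemma 5 gives
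$$\sum_{v\in B}x_v\min(c_v,r_a)\ge r_a/2.$$
So each ball can be assigned one of two types:
$$\text{(H)}\ \sum_{v\in B\text{ heavy}}x_v\ge\tfrac14,\qquad\qquad\text{(L)}\ \sum_{v\in B\text{ light}}c_vx_v\ge \tfrac{r_a}4 .$$

**Type H.** The vector $4x$ fractionally hits the heavy part of every type-H ball, at all levels simultaneously. The greedy algorithm finds a hitting set for $N$ sets within a factor $1+\ln N$ of the fractional optimum [Ch79]. It therefore gives a hitting set $S$ with $c(S)=O(\log k)\,C$. Buy $S$.

For each $v\in S$ and each $a<A$ with $r_a<c_v$, create a level-$a$ node at $v$. The terminal of every type-H ball now has a leg to a node of the required level. The values $r_a$ of these nodes sum to at most $2c(S)$.

**Type L.** Fix a level $a$ and scan its type-L balls by increasing scale. Select a ball if it shares no light vertex with a previously selected ball. At most $4C/r_a$ balls are selected. Create a level-$a$ node at the terminal of each selected ball.

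An unselected ball of scale $h$ shares a light vertex with a selected ball of scale at most $h$. Walking through that vertex gives a leg of length at most $4h$ and cost at most $5r_a$. Over all levels, the values $r_a$ of these nodes sum to at most $4AC$.

**Linking.** The nodes satisfy $r_0w=O(\log k)\,C$, and hence $w=O(k\log k)$. Form two towers per pair by Lemma 6, and give both the length $16h$. Apply Lemma 8. Buy the walks realizing the chosen links, and the walks from the terminals to the bottoms of their towers.

These purchases cost $O(r_0w+kr_0)=O(\log k)\,C$. Each pair is connected through its common top with length $O(\log k)\,h_i$. This proves the first statement.

For the second, solve the LP and let its value be $V$. The case $V=0$ is trivial. Otherwise take $h_i=\ell_i+V/(kd_i)$, so that $\sum_id_ih_i\le2V$. ∎

## 5. Linking towers online

**Lemma 9.** Let $g\ge1$ be a known integer such that there are at most $2^{g^2}$ nodes and all levels are at most $g^2$. Towers arrive one at a time. A deterministic polynomial-time algorithm joins the ends of each tower on arrival by a path of $O(g^3)$ links, at total price $O(w)$.

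*Proof.* Let $Z_a$ be the set of level-$a$ nodes. For each $a$ we keep a graph $H_a$ of bought *local* links on $Z_a\cup Z_{a+1}$. A node is *rich* in $H_a$ if at least $4^g$ nodes lie within distance $2g$ of it in $H_a$.

When a tower arrives, first treat each step $(z_a,z_{a+1})$ as follows.

- If its endpoints are within distance $4g$ in $H_a$, do nothing.
- Otherwise, if some endpoint is not rich, buy the link and add it to $H_a$.
- Otherwise call the step *blocked*. Assign each endpoint an *$a$-leader*: an existing $a$-leader within distance $4g$ in $H_a$ if there is one, and otherwise the endpoint itself, which becomes an $a$-leader.

Leaders with different indices $a$ count as different objects. We also keep an *express graph* whose vertices are the leaders.

Next cut the tower into at most $g$ blocks of at most $g$ steps each. Suppose a block has first blocked step $a$ and last blocked step $b$. Let $\alpha$ be the $a$-leader of $z_a$, and let $\beta$ be the $b$-leader of $z_{b+1}$. If their distance in the express graph exceeds $2g$, buy the link $z_az_{b+1}$ and add the express edge $\alpha\beta$.

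*Length.* An unblocked step takes at most $4g$ links. An express edge is realized by at most $8g+1$ links. So we can go from $z_a$ to $z_{b+1}$ through $\alpha$ and $\beta$ using at most $8g+2g(8g+1)$ links. Each block takes $O(g^2)$ links, and the tower takes $O(g^3)$.

*Price of local links.* The graph $H_a$ has girth at least $4g+2$. Suppose it had a subgraph $H'$ of minimum degree at least 3, and let $uv$ be the last edge of $H'$ to be inserted.

In $H'-uv$, the nodes $u$ and $v$ are more than $4g$ apart. Each of them starts at least $2^{2g}$ non-backtracking walks of length $2g$. By the girth bound, the walks from either node have distinct endpoints. So both nodes were rich when $uv$ was inserted, a contradiction.

Hence $H_a$ has at most $2|Z_a\cup Z_{a+1}|$ edges, each of price $2^{a+1}$. The total is $O(w)$.

*Price of express links.* Take the radius-$2g$ ball in $H_a$ around each $a$-leader at the time of its appointment. These balls are disjoint, because a new leader is more than $4g$ from all earlier ones and distances only decrease. So there are at most $|Z_a\cup Z_{a+1}|/4^g$ $a$-leaders, and fewer than $2^{g^2}$ leaders in all.

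The express graph has girth at least $2g+2$. A subgraph of minimum degree above $2^g$ would therefore have at least $2^{g^2}$ vertices, which is impossible. By repeatedly deleting a vertex of least degree, we can assign each express edge to one of its endpoints, with at most $2^g$ edges per leader.

An express edge incident to an $a$-leader has price at most $2^{a+g}$. The total price is at most
$$\sum_a\frac{|Z_a\cup Z_{a+1}|}{4^g}\cdot2^g\cdot2^{a+g}\le2w.\qquad∎$$

## 6. The online algorithm

Let $D_i=\min_P\big(c(P)+d_i\ell(P)\big)$ be the cost of serving request $i$ alone. We first treat requests whose values $D_i$ are comparable.

**Proposition 10.** Suppose we are given a power of two $K\ge4$, an integer $\Lambda\ge2$ and a number $M>0$. At most $K$ requests arrive, each with $M/K<D_i\le M$, and their total demand is at most $W$. For edge costs there is a deterministic algorithm with ratio
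$$O\Big(\log K\Big(1+\frac{\log(KW)}{\log\Lambda}\Big)+\Lambda\log^{3/2}K\Big).$$
For node costs there is a randomized algorithm whose ratio has an additional term $O(\log K\log n)$. Both run in polynomial time, and neither needs to know $W$.

Under these hypotheses, $M/K<\mathrm{OPT}\le KM$. Put
$$r_0=M/K^2,\qquad A=3\log K,\qquad g=\lceil\sqrt A\,\rceil,\qquad\sigma=g^3 .$$
Then $r_A=KM\ge \mathrm{OPT}$. A *scale* is an integer power of $\Lambda$. Put $\eta=0$ for edge costs and $\eta=1/\log K$ for node costs.

### 6.1 Tables and tokens

We keep one vector $x$ on the vertices, initially zero. For each scale $h$ and level $a<A$ we keep a *table*. It consists of a set of pending *tokens* and a vertex set $R$, its *region*. Both are initially empty.

Within a table, write $r=r_a$ and $B(u)=B_{r,h}(u)$. A terminal $u$ is *covered* in the table if $B(u)\cap R$ contains a light vertex, or if $x(B(u)\cap R)\ge1$. A covered terminal stays covered, since $R$ and $x$ only grow.

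Tokens are deposited only at uncovered terminals. A token at $u$ *touches* the vertices of $B(u)$. A **deposit** of value $\tau\le r$ at $u$ has three steps.

1. For each $v\in B(u)\cap R$, increase $x_v$ by $\eta\tau(x_v+1/n)/c_v$. All these vertices are heavy.
2. Add a pending token of value $\tau$ at $u$.
3. If some $v\in B(u)$ is touched by pending tokens of total value at least $r+c_v$, choose one such $v$. Buy it and create a level-$a$ node of scale $h$ there. *Spend* all pending tokens touching $v$, and add their balls to $R$.

If step 3 applies, the new token is among those spent. So after every deposit:

> (∗) The pending tokens touching any vertex $v$ have total value less than $r+c_v$.

If $\tau=r$, then $v=u$ qualifies in step 3, because $c_u=0$. The new token is therefore spent, and the light vertex $u$ enters $R$. Thus a deposit of value $r$ makes $u$ covered.

For node costs, each vertex $v$ also draws an independent exponential threshold of rate $3\log K$. We buy $v$ when $x_v$ reaches its threshold. The tables and the vector $x$ never depend on these thresholds.

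### 6.2 Serving a request

Request $i$ tries scales in increasing order. It starts from the largest scale $h$ with $d_ih\le M/K^2$ and continues while $d_ih\le M$. It stops as soon as a trial accepts. Over all requests, the number of scales used is $J=O(1+\log(KW)/\log\Lambda)$.

The **trial** at scale $h$ has *penalty* $\pi=\sigma\Lambda d_ih$ and runs as follows.

1. If the pair is not $(r_A,h)$-close, reject. Otherwise let $L\ge0$ be the least index for which it is $(r_L,h)$-close.
2. For $a=0,\dots,L-1$ and $u\in\{s_i,t_i\}$, check whether $u$ is covered in table $(h,a)$. If it is not, deposit $\min(r_a,\pi)$ at $u$. If this deposit is smaller than $r_a$, reject immediately.
3. Accept.

If every trial rejects, we serve the request alone, at cost $D_i\le M$. If a trial accepts with $L=0$, we use a path witnessing closeness.

If a trial accepts with $L\ge1$, then both terminals are covered at every level $a<L$. For each terminal $u$ and each such level, choose a vertex $v\in B(u)\cap R$ that is light or already bought. If some choice is impossible, declare a *failure* and serve the request alone. There are no failures for edge costs, where $x=0$.

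Since $v\in R$, it lies in the ball $B(u')$ of a spent token. That ball also contains the bought vertex $z$ at which the token was spent. The walk $u\to v\to u'\to z$ has length at most $6h$ and unbought cost at most $7r_a$, so it is a leg.

Form two towers by Lemma 6. Pass them to a copy of the algorithm of Lemma 9 dedicated to scale $h$. That lemma applies because each scale has at most $2KA\le K^3\le2^{g^2}$ nodes. Buy the walks realizing the new links, and the walks to the two bottoms. The request is then routed with length $O(\sigma h)$.

### 6.3 Proof of Proposition 10

Let $\Delta$ be the total value of all deposits. Let $\Pi$ be the total penalty of all rejected trials. Both are deterministic.

**Step 1: the expected cost is $O(\Delta+\Pi+\sigma\,\mathrm{OPT})$.**

- *Nodes and links.* Creating a level-$a$ node at $v$ spends tokens of value at least $r_a+c_v$. So these vertices cost at most $\Delta$, and $r_0$ times the total weight of all nodes is at most $\Delta$. By Lemmas 6 and 9, links cost $O(\Delta)$.
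- *Random purchases.* A deposit raises $c\cdot x$ by at most $2\eta\tau$, because $x(B(u)\cap R)<1$. Vertex $v$ reaches its threshold with probability at most $3x_v\log K$. So these purchases cost at most $6\Delta$ in expectation.
- *Failures.* A fixed set of $x$-value at least 1 contains no bought vertex with probability at most $K^{-3}$. So failures cost at most $2KA\cdot K^{-3}M=O(\mathrm{OPT})$ in expectation.
- *Bottom walks and paths with $L=0$.* Buying these costs $O(Kr_0)=O(\mathrm{OPT})$.
- *Lengths.* A request accepted at scale $h$ pays $O(\sigma d_ih)$. If this is its first trial, that is $O(\sigma M/K^2)$, and these amounts sum to $O(\sigma\,\mathrm{OPT})$. Otherwise its previous trial was rejected with penalty exactly $\sigma d_ih$.
- *Requests rejected at all scales.* The last trial has $\Lambda d_ih>M$, so its penalty exceeds $D_i$.

**Step 2: unfair trials.** Fix an optimal solution, with paths $P_i^*$ and vertex set $F^*$. Call a trial of request $i$ at scale $h$ *fair* if $\ell(P_i^*)\le h$.

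Scales are geometric, so the unfair trials of request $i$ have total penalty at most $2\sigma\Lambda d_i\ell(P_i^*)$. Any trial deposits at most $2\sum_{r_a\le\pi}r_a+\pi\le5\pi$.

A fair trial is never rejected in its first step, since $c(P_i^*)\le r_A$. So a rejected fair trial deposits a token whose value equals its penalty. Writing $\Delta_{\rm fair}$ for the value deposited in fair trials, we get
$$\Delta+\Pi\le2\Delta_{\rm fair}+12\sigma\Lambda\,\mathrm{OPT}.$$

**Step 3: fair trials.** Let a fair token of value $\tau$ charge $\tau\min(c_v,r)/r$ to each $v\in F^*$ that it touches. By Lemma 5, its charges sum to at least $\tau$. Fix $v\in F^*$ with $c_v>0$. We bound the total charge to $v$.

In one table, consider all tokens touching $v$ that were deposited while $v\notin R$. Just before the last of them, none had been spent, since otherwise $v$ would be in $R$. By (∗), their total value is less than $2r+c_v$. Their charge to $v$ is therefore at most
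$$(2r+c_v)\min(c_v,r)/r\le3c_v .$$
There are at most $JA$ tables, so such charges total at most $3JAc_v$.

*Node costs.* It remains to count tokens touching $v$ that were deposited while $v\in R$. At such a deposit, $c_v>r\ge\tau$. The deposit multiplies $x_v+1/n$ by $1+\eta\tau/c_v\ge2^{\eta\tau/c_v}$.

This quantity starts at $1/n$. It never exceeds 4, because it changes only while $x_v<1$ and at most doubles each time. So over all tables together, these tokens have total value at most $c_v\log(4n)/\eta$. Hence
$$\Delta_{\rm fair}=O(JA+\log K\log n)\,c(F^*).$$

*Edge costs.* A token touching $v$ also touches one of the two zero-cost neighbours of $v$. That neighbour is light, so it was outside $R$ when the token was deposited. By the argument using (∗), the tokens of one table touching a given zero-cost vertex have total value less than $2r$.

So in each table the tokens touching $v$ have value less than $4r$, and they charge $v$ at most $4c_v$. Hence $\Delta_{\rm fair}\le4JA\,c(F^*)$.

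The three steps together prove the proposition. ∎

### 6.4 Proofs of Theorems 2 and 4

**Removing $M$.** Requests with $D_i=0$ are served for free. Assign every other request to the integer power $M$ of $K$ with $M/K<D_i\le M$. Run a separate copy of Proposition 10 for each $M$.

Let $M^*$ be the largest value used. The classes $M^*$ and $M^*/K$ each have optimum at most $\mathrm{OPT}$. The optima of all other classes sum to at most $K\cdot M^*/K^2<\mathrm{OPT}$. So this step loses a factor of at most 3.

**Removing $K$.** Let $K=2^{2^p}$, where $p\ge1$ is least such that $K$ is at least the number of requests so far, including the current one. Start a fresh phase whenever $p$ changes. The optimum of each phase is at most $\mathrm{OPT}$.

For node costs take $\Lambda=2$. Since $K\le k^2\le W^2$, a phase has ratio $O(2^p\log(nW))$. Summing over $p$ proves Theorem 4.

For edge costs, also let $q\ge1$ be least such that $2^{2^q}$ is at least the total demand so far. Then $q\ge p$. Start a fresh phase whenever $p$ or $q$ changes, and use $\Lambda=2^{\lceil q/4\rceil}$. A phase has ratio
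$$O\big(2^{p+q}/q+2^{q/4+3p/2}\big)=O(2^{p+q}/q).$$
From phase to phase, $p$ and $q$ never decrease and $p+q$ strictly increases. So the sum is within a constant factor of its last term, which is $O(\log k\log W/\log\log W)$. This proves Theorem 2. ∎

## 7. Proof of Theorem 3

Put
$$m=\Big\lfloor\frac{\log k}4\Big\rfloor,\qquad b=\Big\lfloor\frac{\log W}{4\log\log W}\Big\rfloor,\qquad\rho=mb,\qquad\gamma_j=2^{j-m}.$$
In this section both costs and lengths are on edges.

**The graph.** We define graphs $G_0,\dots,G_m$, each with two *poles*. The graph $G_0$ is a single edge of cost $\gamma_0$ and length 0.

For $j\ge1$, the graph $G_j$ has two poles and a complete binary tree of height $b$. Tree edges have cost 0. An edge from depth $p-1$ to depth $p$ has length $\gamma_j\rho^{-p}$. Each leaf is joined to each of the two poles by its own copy of $G_{j-1}$. We call these copies the *children* of $G_j$.

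The instance is $G_m$, and the sink is one of its poles.

A pole-to-pole path inside $G_j$ crosses a child at each pole. By induction it costs at least $\gamma_j$.

**The requests.** We *activate* $G_m$. Activating a copy of $G_0$ does nothing. To activate a copy of $G_j$ with $j\ge1$:

1. Choose a uniformly random root-to-leaf path $y_0,\dots,y_b$ in its tree.
2. For $p=0,\dots,b-1$ in order, issue a request from $y_p$ to the sink with demand $\rho^p$.
3. Activate the two children at $y_b$.

There are at most $b2^m\le k$ requests, since $b\le\sqrt k$. Since $\rho\le\log^2W$, the total demand is at most $2^m\rho^b\le W$. Exactly $2^{m-j}$ copies of $G_j$ are activated. So the values $\gamma_j$, summed over all requests, total $mb$.

**The optimum.** The activated copies of $G_0$ form a path of cost 1 and length 0 between the poles of $G_m$. This path contains every chosen leaf. A request at $y_p$ can descend to its chosen leaf, paying at most $2\gamma_j/\rho$ for length. Hence $\mathrm{OPT}\le1+2mb/\rho=3$.

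**The online cost.** Fix a deterministic algorithm. Consider the request at $y_p$ in an activated copy $\Gamma$ of $G_j$. If its route uses the edge from $y_p$ to its parent, it pays at least $\rho^p\cdot\gamma_j\rho^{-p}=\gamma_j$ for length.

Otherwise, follow the route until it first reaches a pole of $\Gamma$. It must have crossed, from pole to pole, a child $\Gamma'$ attached to a leaf below $y_p$. So the algorithm owns edges of cost at least $\gamma_j/2$ inside $\Gamma'$.

The route is chosen before $y_{p+1}$ is revealed. With conditional probability $\frac12$, the leaf of $\Gamma'$ is not in the subtree of $y_{p+1}$. In that case we say the request *wastes* $\Gamma'$.

Different requests of $\Gamma$ waste different children, because the abandoned subtrees are disjoint. Moreover, every wasted copy is an unactivated child of an activated copy, so no wasted copy contains another. All wasted copies are therefore edge-disjoint.

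Each request thus accounts for expected cost at least $\gamma_j/4$, and no cost is counted twice. The expected total is at least $mb/4$. By Yao's principle, every randomized algorithm has ratio at least
$$mb/12=\Omega(\log k\log W/\log\log W).$$

**Unit demands.** Take $W=k$ and replace each request of demand $\rho^p$ by $\rho^p$ unit requests. These can be placed at distinct free pendant vertices. Either all of them use the parent edge and together pay at least $\gamma_j$, or one of them crosses a child below $y_p$. The rest of the argument is unchanged. ∎

## 8. What remains open

The graph in Theorem 3 has size $2^{\Theta(mb)}$, so the theorem is tight in $k$ and $W$ but gives only $\Omega(\log n)$ in terms of $n$. For edge costs and $W\le\mathrm{poly}(n)$, the optimal online ratio lies between $\Omega(\log n)$ and $O(\log^2n/\log\log n)$.

Theorem 3 rules out a ratio polylogarithmic in $k$ alone for arbitrary demands. It does not settle the question in [CEKP15] of a demand-independent ratio polylogarithmic in $n$.

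Offline, I do not know whether edge costs admit an $o(\log k)$-approximation.
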